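# The exact domain of Connes' integral and the Weyl law in the critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mu$ be a positive measure on a $d$-dimensional manifold of bounded geometry, and let $T_\mu=(1-\Delta)^{-d/4}\mu\,(1-\Delta)^{-d/4}$. We give necessary and sufficient conditions, involving only the masses of balls, for $T_\mu$ to be of weak trace class, to belong to the Dixmier ideal, to be measurable, and to have Dixmier trace equal to the zeta residue. For absolutely continuous $\mu$ we also characterise the validity of Weyl's law. As a consequence we describe all potentials $V\ge0$ on $\mathbb R^2$ for which $-\Delta-\alpha V$ has $O(\alpha)$ negative eigenvalues, and all those for which Weyl's law holds. We also prove Dixmier measurability for Ahlfors regular measures of fractional dimension, as conjectured by Rozenblum.

## 1. Introduction

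Let $M$ be a complete connected Riemannian manifold of dimension $d\ge1$ with bounded geometry: the injectivity radius is positive, and the curvature and each of its covariant derivatives are bounded. Examples are $\mathbb R^d$ and all closed manifolds. Write $\rho$ for the distance and $B(x,r)$ for open balls, and put
$$L=1-\Delta\ge1,\qquad G=L^{-d/2},\qquad \kappa=(2\pi)^{-d}|S^{d-1}|.$$
Let $H$ be the Sobolev space with norm $\|u\|_H=\|L^{d/4}u\|_2$.

Let $\mu\ge0$ be a Radon measure. If the restriction map $C_c^\infty(M)\to L^2(\mu)$ extends to a bounded map $\iota:H\to L^2(\mu)$, set
$$T_\mu=G^{1/2}\mu\,G^{1/2}:=(\iota G^{1/2})^*(\iota G^{1/2}).$$
An atom makes $\iota$ unbounded (see Lemma 4.1), so **all measures are assumed to have no atoms**. For $\mu=V\,d\mathrm{vol}$ we write $T_V$.

Define $n_\mu(\lambda)$ as the supremum of the dimensions of subspaces of $C_c^\infty(M)$ whose nonzero elements satisfy $\int|u|^2d\mu>\lambda\|u\|_H^2$. If $T_\mu$ is compact, with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$, then $n_\mu(\lambda)=\#\{k:\lambda_k>\lambda\}$. Put $\Sigma_\mu(t)=\sum_{k\le t}\lambda_k$.

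The weak trace class $\mathcal L_{1,\infty}$ is defined by $\|T_\mu\|_{1,\infty}=\sup_\lambda\lambda n_\mu(\lambda)<\infty$. The Dixmier ideal $\mathcal M_{1,\infty}$ is defined by $\Sigma_\mu(t)=O(\log t)$. The Dixmier traces are $\operatorname{Tr}_\omega T_\mu=\omega\text{-}\lim\Sigma_\mu(t)/\log t$, and $T_\mu$ is *measurable* if they all agree. By [LSS], this happens exactly when $\Sigma_\mu(t)/\log t$ converges.

### 1.1. Previous results

**Noncommutative integration.** Connes [Co] proved that $\operatorname{Tr}_\omega T_V=\frac\kappa d\int V$ for smooth $V$ on a closed manifold. The zeta residue gives this value much more generally. The uniform on-diagonal heat kernel asymptotics show that, for every finite $\mu$,
$$\lim_{z\downarrow1}(z-1)\operatorname{Tr}(G^{z/2}\mu\,G^{z/2})=\lim_{z\downarrow1}(z-1)\int G^z(x,x)\,d\mu=\frac\kappa d\,\mu(M).\tag{1.1}$$
The Dixmier trace, however, need not exist for $V\in L^1$ [LPS]. Carey, Gayral, Rennie and Sukochev [CGRS] asked what the right integral is on a locally compact space. In an abstract setting they proved that the two integrals agree for bounded elements, under additional summability and commutator hypotheses.

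On manifolds the best known results are sufficient conditions.

- On $\mathbb R^d$, $V\in L\log L$ implies $T_V\in\mathcal M_{1,\infty}$ (Lord, Sukochev and Zanin [LSZ]).
- On closed manifolds, $V\in L\log L$ implies $T_V\in\mathcal L_{1,\infty}$ and Weyl asymptotics [So, SZ1, SZ2, Ro, Po]. This was recently extended to quantum tori [LZ].
- On $\mathbb R^d$, $T_V\in\mathcal L_{1,\infty}$ if in addition $\int V\log(1+|x|)<\infty$, and no rearrangement invariant norm of $V$ controls $\|T_V\|_{1,\infty}$ [SZ1].

**Schrödinger operators in the plane.** Let $N_-(V)$ be the number of negative eigenvalues of $-\Delta-V$, where $V\ge0$. For $d\ge3$, the Cwikel–Lieb–Rozenblum theorem shows that semiclassical growth and Weyl's law are both equivalent to $V\in L^{d/2}$. For $d=2$, Birman and Laptev [BL] showed that these two properties are not even equivalent to each other.

Sufficient conditions are given in [So, BL, GN, LS2, Sh], the strongest being Shargorodsky's [Sh]. Laptev and Solomyak found necessary and sufficient conditions for radial potentials [LS1], and a criterion for Weyl's law within a class of nonradial ones [LS2]. The general characterisation is stated as open in [LS2, §1.1] and [Ro, §1.4].

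**Singular measures.** Rozenblum [Ro], building on joint work with Shargorodsky, proved measurability for a wide class of measures on rectifiable sets. He conjectured that it also holds for Ahlfors regular measures of fractional dimension [Ro, §1.5]. Related Weyl laws are known for Liouville measure [BW] and for classes of non-arithmetic self-similar measures [KF].

### 1.2. New results

The letters $m$ and $\sigma$ always range over $2^{\mathbb Z}$. Define
$$\ell_m(x)=\int_0^1\mathbf 1\big[m<\mu(B(x,s))\le2m\big]\frac{ds}s,\qquad
\mathcal N_\mu(\lambda)=\sum_{m\le\lambda}\frac1m\,\mu\{x:m\,\ell_m(x)>\lambda\}.$$
Thus $\ell_m(x)$ is the logarithmic length of the annulus about $x$ across which the enclosed mass grows from $m$ to $2m$. We call this annulus a *neck*. Roughly, $\mathcal N_\mu(\lambda)$ counts the long necks whose mass times length exceeds $\lambda$.

Put $\eta=1/(d+5)$ and $w_\gamma(b)=\min(b^\gamma,b^{-\eta})$. The constants $c,C$ depend only on $M$ and on any indicated parameters.

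**Theorem 1.**

(a) *For finite $\mu$ and all $\lambda,\gamma>0$,*
$$\mathcal N_\mu(\lambda)\le24\,n_\mu(c\lambda)+\frac{C\mu(M)}\lambda,\qquad
\lambda n_\mu(\lambda)\le C_\gamma\Big(\mu(M)+\sum_\sigma w_\gamma(\sigma/\lambda)\,\sigma\mathcal N_\mu(\sigma)\Big).$$

(b) *For every $\mu$, with either side finite exactly when the other is,*
$$\|T_\mu\|_{1,\infty}\asymp\mu(M)+\sup_{\lambda>0}\lambda\,\mathcal N_\mu(\lambda).$$

(c) *Let $\mu$ be finite and $\theta\ge1$. As $\lambda\to0$, $n_\mu(\lambda)=O(\lambda^{-\theta})$ if and only if $\mathcal N_\mu(\lambda)=O(\lambda^{-\theta})$. In that case $T_\mu$ is compact.*

**Theorem 2.** *Let $\mu=V\,d\mathrm{vol}$ and $T_V\in\mathcal L_{1,\infty}$. Then $\liminf_{\lambda\to0}\lambda n_\mu(\lambda)\ge\frac\kappa d\int V$, and*
$$\limsup_{\lambda\to0}\lambda n_\mu(\lambda)-\frac\kappa d\int V\ \asymp\ \limsup_{\lambda\to0}\lambda\,\mathcal N_\mu(\lambda).$$
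*In particular, Weyl's law $\lambda n_\mu(\lambda)\to\frac\kappa d\int V$ holds if and only if $\lambda\mathcal N_\mu(\lambda)\to0$.*

For $0\le V\in L^1_{\rm loc}(\mathbb R^2)$ we define $N_-(V)$ as the Morse index of $\int(|\nabla u|^2-V|u|^2)$ on $C_c^\infty(\mathbb R^2)$. For $V\in L^1$, let $\mathcal N_V=\mathcal N_\mu$, where $\mu$ is the image of $V\,dx$ on the unit sphere $M=S^2$ under stereographic projection.

**Theorem 3.** *Let $0\le V\in L^1_{\rm loc}(\mathbb R^2)$ and let $\alpha\to\infty$.*

(a) *$N_-(\alpha V)=O(\alpha)$ if and only if $V\in L^1$ and $\mathcal N_V(1/\alpha)=O(\alpha)$. The same holds with $O(\alpha^\theta)$ on both sides, for every $\theta>1$.*

(b) *$\alpha^{-1}N_-(\alpha V)\to\frac1{4\pi}\int V<\infty$ if and only if $V\in L^1$ and $\mathcal N_V(1/\alpha)=o(\alpha)$.*

The Dixmier ideal is governed by a second functional:
$$f_\lambda(x)=\int_0^1\mathbf 1\Big[\mu(B(x,s))\log\frac es>\lambda\Big]\frac{ds}s,\qquad F_\mu(\lambda)=\int f_\lambda\,d\mu .$$

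**Theorem 4.** *$T_\mu\in\mathcal M_{1,\infty}$ if and only if $\mu$ is finite and $F_\mu(1/t)=O(\log t)$ as $t\to\infty$. In that case*
$$\Sigma_\mu(t)-o(\log t)\le\kappa F_\mu(1/t)\le\Sigma_\mu(t\log^2t)+o(\log t),\tag{1.2}$$
*and the following hold.*

(a) *$T_\mu$ is measurable if and only if $F_\mu(1/t)/\log t$ converges, and then*
$$\operatorname{Tr}_\omega T_\mu=\kappa\lim_{t\to\infty}\frac{F_\mu(1/t)}{\log t}.$$

(b) *Every Dixmier trace of $T_\mu$ is at least the zeta residue (1.1). They all equal it if and only if $F_\mu(1/t)/\log t\to\mu(M)/d$.*

**Corollary 5.** *Let $\mu$ be finite, and suppose that for some $\beta>0$*
$$\int\log_+\Big(\sup_{r\le1}r^{-\beta}\mu(B(x,r))\Big)d\mu(x)<\infty .$$
*Suppose that the local dimension $D(x)=\lim_{r\to0}\log\mu(B(x,r))/\log r$ exists $\mu$-a.e. Then $T_\mu$ is measurable and*
$$\operatorname{Tr}_\omega T_\mu=\kappa\int\frac{d\mu(x)}{D(x)}.$$
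*In particular, let $\nu(B(x,r))\asymp r^\beta$ for $x\in\operatorname{supp}\nu$ and $r\le1$, and let $V$ be real with $\int|V|\log(e+|V|)\,d\nu<\infty$. Then $T_{V\nu}=T_{V_+\nu}-T_{V_-\nu}$ is measurable and $\operatorname{Tr}_\omega T_{V\nu}=\frac\kappa\beta\int V\,d\nu$.*

Theorem 3 solves the problem stated in [LS2]. Theorem 4 settles the comparison between the two integrals of [CGRS] for positive measures on manifolds of bounded geometry; we do not treat general spectral triples. Corollary 5 proves Rozenblum's conjecture for Dixmier traces and for his principal operator $(1-\Delta)^{-d/4}$.

Several ingredients have classical origins. Test functions on disjoint annuli come from Korevaar [Ko] and Grigor'yan, Netrusov and Yau [GNY]. Finite rank approximation on sets of equal mass goes back to Birman, Solomyak and Rozenblum (see [BS2]). Splitting an operator at a threshold in phase space follows Cwikel [Cw]. The new step is to group the scales *at each point* by the mass they enclose, and to approximate each neck by finitely many vectors (Lemma 3.1).

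## 2. Preliminaries

In Sections 2–4 the measure $\mu$ is finite. For a compact operator $X$, let $n(X,\lambda)$ be the number of singular values whose square exceeds $\lambda$, and let $\|X\|_p$ be the Schatten norm. We use the standard inequalities
$$n(X+Y,(a+b)^2)\le n(X,a^2)+n(Y,b^2),\qquad n(X,\lambda)\le\lambda^{-p}\|X\|_{2p}^{2p}.\tag{2.1}$$

### 2.1. Necks and cores

Let
$$r_m(x)=\sup\{r\le1:\mu(B(x,r))\le m\},\qquad I_m(x)=(r_m(x),r_{2m}(x)].$$
The function $r_m$ is 1-Lipschitz, and $\mu(B(x,r_m(x)))\le m$. Since $\mu$ is finite and has no atoms, $\inf_xr_m(x)>0$. We have $\ell_m=\log(r_{2m}/r_m)$. For $x\in\operatorname{supp}\mu$, the intervals $I_m(x)$ partition $(0,1]$.

If $\ell_m(x)>0$, then $r_m(x)<1$. Hence the *core*
$$C_m(x)=\{y:\rho(x,y)\le r_m(x)\}$$
has mass at least $m$. For $y\in C_m(x)$, the Lipschitz property gives
$$r_m(y)\le2r_m(x),\qquad 1-e^{-\ell_m(x)}\le\frac{r_{2m}(y)}{r_{2m}(x)}\le2.\tag{2.2}$$
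Consequently,
$$\ell_m(x)>4,\ \ y\in C_m(x)\quad\Longrightarrow\quad\ell_m(y)\ge\ell_m(x)-\log4>\tfrac12\ell_m(x).\tag{2.3}$$

**Lemma 2.1.** *If $\mathcal N_\mu(\lambda_0)<\infty$, then $\mathcal N_\mu$ is bounded on $[\lambda_0,\infty)$ and vanishes for large $\lambda$.*

*Proof.* For $\lambda\ge\lambda_0$ we have $\mathcal N_\mu(\lambda)\le\mathcal N_\mu(\lambda_0)+2\mu(M)/\lambda_0$.

Suppose $m\le\lambda_0/2$ and $m\ell_m(x)>2\lambda_0$ for some $x$. By (2.3), the term of $\mathcal N_\mu(\lambda_0)$ with index $m$ is at least 1. So there are only finitely many such $m$. Each $\ell_m$ is bounded, and $\ell_m=0$ for $m\ge\mu(M)$. Hence $\sup_{m,x}m\ell_m(x)<\infty$. ∎

### 2.2. Decomposition into scales

Fix a real even Schwartz function $\psi$ with $\operatorname{supp}\hat\psi\subset[-\frac13,\frac13]$ and $\int_0^\infty s^{d-1}\psi(s)^2ds=1$. Give $\Lambda=(0,1]\cup\{\infty\}$ the measure $\tau$ equal to $ds/s$ on $(0,1]$, with unit mass at $\infty$. Put
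$$\Psi_s=s^{d/2}\psi(s\sqrt L)\quad(s\le1),\qquad\Psi_\infty=\Big(\int_1^\infty s^{d-1}\psi(s\sqrt L)^2ds\Big)^{1/2}.$$
Then $\int\Psi_s^2\,d\tau=G$. Define $\phi_s(x)\in L^2(M)$ by $(\Psi_sf)(x)=\langle f,\phi_s(x)\rangle$. These vectors have three properties.

- **(P1)** $\|\phi_s(x)\|\le C$ for $s\in\Lambda$, and $\|\phi_s(x)-\phi_s(y)\|\le C\rho(x,y)/s$ for $s\le1$.
- **(P2)** $\phi_s(x)\perp\phi_s(y)$ if $s\le1$ and $\rho(x,y)\ge s$.
- **(P3)** $\|\phi_s(x)\|^2\to\kappa$ as $s\to0$, uniformly in $x$.

They are standard consequences of bounded geometry (see [CGT]). Property (P1) follows from the Sobolev inequality for the rescaled metric,
$$\|v\|_\infty+s\|\nabla v\|_\infty\le Cs^{-d/2}\|(1+s^2L)^dv\|_2,\qquad0<s\le1.\tag{2.4}$$
Finite propagation speed shows that $\phi_s(x)$ is supported within distance $s/3$ of $x$, which gives (P2). Finally, $(4\pi t)^{d/2}e^{t\Delta}(x,x)\to1$ uniformly as $t\to0$. By Karamata's argument, $s^d\psi^2(s\sqrt L)(x,x)\to(2\pi)^{-d}\int\psi(|\xi|)^2d\xi=\kappa$ uniformly, which is (P3).

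Let $\mathcal H=L^2(\Lambda,\tau;L^2(M))$. On the dense subspace $\mathcal H_0$ where $\int\|g_s\|\,d\tau<\infty$, define
$$Sg(x)=\int\langle g_s,\phi_s(x)\rangle\,d\tau(s).$$
We regard $S$ as a map into $L^2(\mu)$.

The map $Wu=(\Psi_sL^{d/2}u)_s$ is an isometry $H\to\mathcal H$, with $W^*g=\int\Psi_sg_s\,d\tau$. It sends $C_c^\infty$ into $\mathcal H_0$, and $\iota=SW$ on $C_c^\infty$. Conversely, if $\iota$ is bounded, then $S=\iota W^*$. Indeed, if $g$ vanishes for small $s$, then $W^*g$ lies in every Sobolev space, so it is a limit of $C_c^\infty$ functions both in $H$ and uniformly. General $g\in\mathcal H_0$ follow by truncation.

Thus $S$ and $\iota$ are bounded or compact together, and in the compact case $n_\mu(\lambda)=n(S,\lambda)$. The same applies to $\mathbf 1_ES$ and the restriction $\mu|_E$ to a Borel set $E$.

For a Borel set $\mathcal A\subset M\times(0,1]$, put
$$S_{\mathcal A}g(x)=\int_0^1\mathbf 1_{\mathcal A}(x,s)\langle g_s,\phi_s(x)\rangle\frac{ds}s,\qquad
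k_{\mathcal A}(x,y)=\int_0^1\mathbf 1_{\mathcal A}(x,s)\,\mathbf 1[\rho(x,y)<s]\frac{ds}s.$$

**Lemma 2.2.** *For $2\le p<\infty$ and $p'=p/(p-1)$,*
$$\|S_{\mathcal A}\|_{2p}^{2p}\le C_p\int\|k_{\mathcal A}(x,\cdot)\|_{L^{p'}(\mu)}^p\,d\mu(x).$$

*Proof.* We use Russo's inequality [Ru]: an operator $K$ on $L^2(\mu)$ with square integrable Hermitian kernel satisfies $\|K\|_p^p\le\int\|K(x,\cdot)\|_{L^{p'}}^p\,d\mu(x)$ for $p\ge2$.

First let $\mathcal A\subset\{s>\delta\}$. Then $S_{\mathcal A}S_{\mathcal A}^*$ has a bounded Hermitian kernel. By (P1) and (P2), its modulus is at most $Ck_{\mathcal A}$, and Russo's inequality gives the claim.

In general, truncate $\mathcal A$ and let $\delta\to0$. The truncated operators converge strongly on $\mathcal H_0$, and Schatten norms are lower semicontinuous. ∎

## 3. The upper bound

In this section $t$ ranges over $\{4,8,16,\dots\}$. Put
$$X_{m,4}=\{0<\ell_m\le4\},\qquad Y_{m,4}=M,$$
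$$X_{m,t}=\{t/2<\ell_m\le t\},\qquad Y_{m,t}=\{\ell_m>t/4\}\qquad(t\ge8).$$
By (2.3), $C_m(x)\subset Y_{m,t}$ for $x\in X_{m,t}$. Let $\Phi_m(x)\in\mathcal H$ be the function $s\mapsto\mathbf 1_{I_m(x)}(s)\phi_s(x)$.

**Lemma 3.1.** *For every $q\ge1$ there is a set $\mathcal V\subset\mathcal H$ with*
$$\#\mathcal V\le Cq^{d+4}\mu(Y_{m,t})/m$$
*and the following property. For each $x\in X_{m,t}$, some $v\in\mathcal V\cup\{0\}$ vanishes for $s\notin I_m(x)$ and satisfies $\|\Phi_m(x)-v\|^2\le Ct/q$.*

*Proof.* If $\ell_m(x)\le t/q$, take $v=0$. Let $X$ be the set of remaining points of $X_{m,t}$.

Choose $x_1\in X$ with $r_m(x_1)\le2\inf_Xr_m$. Delete from $X$ all points whose core meets $C_m(x_1)$, and repeat with what is left. The chosen cores are disjoint subsets of $Y_{m,t}$ of mass at least $m$. So the process stops after at most $\mu(Y_{m,t})/m$ steps.

Suppose $x$ is deleted at step $i$. Then $r_m(x_i)\le2r_m(x)$, so $\rho(x,x_i)\le3r_m(x)$. Apply (2.2) at a common point of the two cores. Since $1-e^{-1/q}\ge1/(2q)$, we get
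$$\frac1{4q}\le\frac{r_{2m}(x)}{r_{2m}(x_i)}\le4q.$$
Hence $\log I_m(x)$ lies in an interval of length $t+2\log(4q)$ that depends only on $i$. This interval contains at most $Cq^2$ points of the grid $(t/q)\mathbb Z$.

Let $a\le b$ be the smallest and largest elements of $I_m(x)$ whose logarithms lie in this grid. They exist because $\ell_m(x)>t/q$. We have $x\in B(x_i,3a)$. For each pair $(i,a)$, fix an $(a/q)$-net of this ball with at most $Cq^d$ points. Choose $z$ in the net with $\rho(x,z)\le a/q$, and put
$$v_s=\mathbf 1_{[a,b]}(s)\,\phi_s(z).$$
For each $i$ there are at most $Cq^{d+4}$ possible triples $(a,b,z)$. The set $I_m(x)\setminus[a,b]$ has $\tau$-measure at most $2t/q$. Therefore (P1) gives
$$\|\Phi_m(x)-v\|^2\le\frac{Ct}q+C\int_a^\infty\Big(\frac a{qs}\Big)^2\frac{ds}s\le\frac{Ct}q.\qquad∎$$

**Proposition 3.2.** *For every Borel set $E$, integer $J\ge1$ and $\lambda,\gamma>0$,*
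$$\lambda\,n_{\mu|_E}(\lambda)\le C_\gamma\Big(J\mu(E)+2^{-\eta J}\mu(M)+\sum_\sigma w_\gamma(\sigma/\lambda)\,\sigma\mathcal N_\mu(\sigma)\Big).$$
*If the right side is finite, then $T_{\mu|_E}$ is compact.*

*Proof.* Assume that the right side is finite. Put
$$a(\sigma)=\sum_{mt=\sigma,\ t\ge8}t\,\mu(Y_{m,t})=\sigma\sum_{m\le\sigma/8}\frac{\mu\{m\ell_m>\sigma/4\}}m\le\sigma\,\mathcal N_\mu(\sigma/4).\tag{3.1}$$
Up to a null set, $E\times(0,1]$ is partitioned by the sets
$$\mathcal A_\sigma=\bigcup_{mt=\sigma}\{(x,s):x\in E\cap X_{m,t},\ s\in I_m(x)\}.$$
Write $\mathbf 1_ES=S'+S''$, where $S''=\sum_{\sigma\le\lambda}S_{\mathcal A_\sigma}$.

*The part $S''$.* Take $p=2+\gamma$. We have
$$k_{\mathcal A_\sigma}(x,\cdot)\le\sum_{mt=\sigma}t\,\mathbf 1_{E\cap X_{m,t}}(x)\,\mathbf 1_{B(x,r_{2m}(x))}.$$
The ball has mass at most $2m$, so
$$\|k_{\mathcal A_\sigma}(x,\cdot)\|_{L^{p'}}^p\le\Big(2\sigma\sum_{mt=\sigma}m^{-1/p}\mathbf 1_{E\cap X_{m,t}}(x)\Big)^p\le C_p\,\sigma^p\sum_{mt=\sigma}m^{-1}\mathbf 1_{E\cap X_{m,t}}(x).$$
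The last step holds because a sum of distinct terms of a geometric progression is comparable to their supremum. Lemma 2.2 now gives
$$\|S_{\mathcal A_\sigma}\|_{2p}^{2p}\le C_p\,\sigma^{p-1}\big(\mu(E)+a(\sigma)\big).$$
By the triangle and Hölder inequalities, $\|S''\|_{2p}^{2p}\le C_p\sum_{\sigma\le\lambda}(\lambda/\sigma)\|S_{\mathcal A_\sigma}\|_{2p}^{2p}$. Thus $S''$ is compact, and (2.1) yields
$$\lambda\,n(S'',\lambda/4)\le C_\gamma\Big(\mu(E)+\sum_{\sigma\le\lambda}(\sigma/\lambda)^\gamma a(\sigma)\Big).\tag{3.2}$$

*The part $S'$.* For $x\in E$ we have $S'g(x)=\int\langle g_s,\Phi(x)_s\rangle\,d\tau$. Here $\Phi(x)$ consists of the component $\phi_\infty(x)$ and those $\Phi_m(x)$ for which $x\in X_{m,t}$ with $mt>\lambda$.

Approximate by zero the component at $\infty$, and also the components belonging to the $J$ pairs $(m,4)$ with $\lambda<4m\le2^J\lambda$. To every other pair $(m,t)$ with $mt>\lambda$, apply Lemma 3.1 with $q=(mt/\lambda)^\eta$. Since $q^{d+5}=mt/\lambda$, such a pair contributes at most $C\lambda^{-1}(t/q)\mu(Y_{m,t})$ vectors. Summing over these pairs, put
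$$Z=\sum\frac tq\,\mu(Y_{m,t})\le C2^{-\eta J}\mu(M)+\sum_{\sigma>\lambda}(\lambda/\sigma)^\eta a(\sigma).\tag{3.3}$$
There are at most $CZ/\lambda$ vectors in all. Let $P$ be the orthogonal projection onto their span.

For $x\in E$, let $v(x)$ be the sum of the approximating vectors chosen for $x$. The errors for different $m$ are supported in the disjoint intervals $I_m(x)$, so they are orthogonal. Hence
$$\|\Phi(x)-v(x)\|^2\le CJ+C\sum\frac tq\,\mathbf 1_{X_{m,t}}(x).$$
The integral of the right side over $E$ is at most $C(J\mu(E)+Z)$. The vector $v(x)$ lies in the range of $P$ and takes finitely many values. It follows that $S'$ is Hilbert–Schmidt and
$$\|S'(1-P)\|_2^2=\int_E\|(1-P)\Phi(x)\|^2d\mu\le C(J\mu(E)+Z).$$
Therefore
$$\lambda\,n(S',\lambda/4)\le\lambda\operatorname{rank}P+4\|S'(1-P)\|_2^2\le C(J\mu(E)+Z).$$
Combining this with (2.1) and (3.1)–(3.3) proves the proposition. ∎

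## 4. The lower bound

Fix a smooth function $0\le\chi\le1$ equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Fix $s_*\in(0,\frac1{20}]$ smaller than a quarter of the injectivity radius. For $2^{-j}\le s_*$, put $b_{x,j}=\chi(2^j\rho(x,\cdot))\in C_c^\infty(M)$.

**Lemma 4.1.** *Let $u=\sum c_{x,j}b_{x,j}$ be a finite sum in which functions with the same $j$ have disjoint supports. Then $\|u\|_H^2\le C\sum|c_{x,j}|^2$.*

*Proof.* Let $v_j=\sum_xc_{x,j}b_{x,j}$ and $e_j^2=\sum_x|c_{x,j}|^2$. Bounded geometry gives $\|v_j\|_2\le C2^{-jd/2}e_j$ and $\|L^dv_j\|_2\le C2^{3jd/2}e_j$. Hence $\|L^{d/2}v_j\|_2\le C2^{jd/2}e_j$. For $i\le j$,
$$|\langle v_i,v_j\rangle_H|\le\|L^{d/2}v_i\|_2\|v_j\|_2\le C2^{-(j-i)d/2}e_ie_j.$$
Summing over $i$ and $j$ gives the claim. ∎

In particular, a sum of $k$ concentric bumps has value $k$ at the centre and squared norm $O(k)$. This is why atoms make $\iota$ unbounded.

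**Proposition 4.2.** *There are constants $t_0\ge4$ and $c>0$ with the following property. Let $t\ge t_0$, and let $E$ be a Borel set containing $C_m(x)$ whenever $\ell_m(x)>t$. Then for all $\lambda>0$,*
$$\sum_{m\le\lambda/t}\frac1m\,\mu\{m\ell_m>\lambda\}\le24\,n_{\mu|_E}(c\lambda).$$

*Proof.* Split the values $m\le\lambda/t$ into six classes, in each of which all ratios are powers of 64. We work in one class.

For each $m$, apply the $5r$-covering lemma to the balls $B(x,r_{2m}(x)/5)$ with $m\ell_m(x)>\lambda$. Their fivefold enlargements have mass at most $2m$. We therefore obtain at least $\mu\{m\ell_m>\lambda\}/(2m)$ disjoint balls.

Take any $K<\infty$ of the balls so obtained, with centres $x_i$ and levels $m_i$. Denote them by $O_i$, and put $C_i=C_{m_i}(x_i)\subset O_i\cap E$. It suffices to prove that $n_{\mu|_E}(c\lambda)\ge K/2$.

*Step 1: test functions.* Let $u_i$ be the sum of the $b_{x_i,j}$ over all $j$ with
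$$r_{m_i}(x_i)\le2^{-j}\le s_*\,r_{2m_i}(x_i),$$
and let $h_i$ be the number of these $j$. If $t_0$ is large enough, then $h_i\ge\ell_{m_i}(x_i)>\lambda/m_i$. We have $0\le u_i\le h_i\mathbf 1_{O_i}$, and $u_i=h_i$ on $C_i$.

Bumps with the same $j$ belonging to different indices $i,k$ have disjoint supports. If $m_i=m_k$, this holds because $O_i\cap O_k=\emptyset$. If $m_i>m_k$ and the supports met, we would have $C_i\subset B(x_k,6\cdot2^{-j})\subset B(x_k,r_{2m_k}(x_k))$. This gives $m_i\le2m_k$, a contradiction. So Lemma 4.1 yields
$$\Big\|\sum c_iu_i\Big\|_H^2\le C\sum|c_i|^2h_i.\tag{4.1}$$

*Step 2: discarding crowded necks.* Let $U_m=\bigcup_{m_k=m}O_k$ and
$$\delta_i=\frac1{m_i}\sum_{m<m_i}(m_i/m)^{1/6}\mu(O_i\cap U_m).$$
Balls of the same level are disjoint, and $\mu(O_k)\le2m_k$. Exchanging the order of summation gives
$$\sum_i\delta_i\le\sum_k\sum_{n\ge1}\frac{2^n\cdot2m_k}{64^nm_k}=\frac{2K}{31}.$$
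Hence at least $K/2$ indices satisfy $\delta_i\le1/4$. Call them *good*. For good $i$, the sets $D_i=C_i\setminus\bigcup_{m<m_i}U_m$ are pairwise disjoint subsets of $E$, and $\mu(D_i)\ge\frac34m_i$.

*Step 3: the quadratic form.* Let $u=\sum c_iu_i$, summed over the good indices, and let $u^{(m)}$ be the part of this sum with $m_i=m$. On $D_i$ we have $u=c_ih_i+\sum_{m>m_i}u^{(m)}$. By Cauchy–Schwarz, on $D_i$,
$$|u|^2\ge\tfrac12|c_i|^2h_i^2-\sum_{m>m_i}(m/m_i)^{1/6}|u^{(m)}|^2.$$
Integrate over $D_i$ and sum over $i$. The subtracted terms total at most
$$\sum_m\sum_{m'<m}(m/m')^{1/6}\int_{U_{m'}}|u^{(m)}|^2d\mu\le\sum_k|c_k|^2h_k^2m_k\delta_k.$$
Therefore
$$\int_E|u|^2d\mu\ge\Big(\frac38-\frac14\Big)\sum|c_i|^2h_i^2m_i\ge\frac\lambda8\sum|c_i|^2h_i.$$
In particular the good $u_i$ are linearly independent. Comparison with (4.1) gives $n_{\mu|_E}(c\lambda)\ge K/2$. ∎

## 5. The Dixmier trace

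### Proof of Theorem 4

*Step 1: sufficiency.* Suppose that $\mu$ is finite and $F_\mu(1/t)=O(\log t)$. Put $\lambda=1/t$ and
$$\mathcal A=\{(x,s):\mu(B(x,s))\log(e/s)\le\lambda\}.$$
By (P1) and (P3), for every $\varepsilon>0$,
$$\|S-S_{\mathcal A}\|_2^2\le(\kappa+\varepsilon)F_\mu(\lambda)+C_\varepsilon\mu(M).$$
Writing $k_{\mathcal A}^2$ as a double integral and ordering the two variables, we get
$$k_{\mathcal A}(x,y)^2\le2\int_0^1\mathbf 1_{\mathcal A}(x,s)\,\mathbf 1[\rho(x,y)<s]\log\frac1s\,\frac{ds}s.$$
Lemma 2.2 with $p=2$ and the layer cake formula now give
$$\|S_{\mathcal A}\|_4^4\le C\iint_{\mathcal A}\mu(B(x,s))\log\frac es\,\frac{ds}s\,d\mu(x)\le C\int_0^\lambda F_\mu(\xi)\,d\xi=O\Big(\frac{\log t}t\Big).$$
So $S$ is compact. The $\ell^2$-norm of the first $\lfloor t\rfloor$ singular values is a norm on compact operators. Hence
$$\Sigma_\mu(t)^{1/2}\le\|S-S_{\mathcal A}\|_2+t^{1/4}\|S_{\mathcal A}\|_4=\|S-S_{\mathcal A}\|_2+O\big((\log t)^{1/4}\big).$$
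This proves that $T_\mu\in\mathcal M_{1,\infty}$ and gives the first inequality in (1.2).

*Step 2: necessity for finite $\mu$.* Suppose that $T_\mu\in\mathcal M_{1,\infty}$, and fix $0<\varepsilon<\min(1,\kappa/2)$. For $i\ge0$ put
$$h_i=(1+\varepsilon)^i,\qquad s_i=e^{-h_i},\qquad Z_i=\{x:3h_i\,\mu(B(x,s_i))>\lambda\}.$$
Choose a maximal disjoint family of balls $B(z,s_i)$ with centres in $Z_i$. Let $U_i$ be the union of the corresponding balls $B(z,2s_i)$. Then $Z_i\subset U_i$, and the family has at most $3h_i\mu(U_i)/\lambda$ members. Set
$$g_I=\max_{i\le I}h_i\mathbf 1_{U_i},\qquad Q_I=\int g_I\,d\mu<\infty.$$

If $s_{i+1}<s\le s_i$, then $\log(e/s)\le3h_i$. For such $s$, the inequality $\mu(B(x,s))\log(e/s)>\lambda$ therefore implies $x\in Z_i$. It follows that $f_\lambda\le1+(1+\varepsilon)\sup_Ig_I$, and so
$$F_\mu(\lambda)\le\mu(M)+(1+\varepsilon)\sup_IQ_I.\tag{5.1}$$

Let $P$ be the projection onto the span of the vectors $v_s=\mathbf 1_{(s_i,1]}(s)\phi_s(z)$, where $i\le I$ and $z$ runs over the chosen centres of level $i$. Since $\sum_{i\le I}h_i\mathbf 1_{U_i}\le2g_I/\varepsilon$, we have $\operatorname{rank}P\le6Q_I/(\varepsilon\lambda)$.

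Suppose $g_I(x)=h_i$. Take such a vector $v$ of level $i$ with $\rho(x,z)<2s_i$. By (P1), $|Sv(x)-\|v\|^2|\le C$. Hence, for an orthonormal basis $(e_k)$ of the range of $P$ and $v\neq0$,
$$\sum_k|Se_k(x)|^2\ge\frac{|Sv(x)|^2}{\|v\|^2}\ge\|v\|^2-2C\ge(\kappa-\varepsilon)h_i-C_\varepsilon,$$
where the last step uses (P3). The resulting bound is trivial if $v=0$. Integrating and using Ky Fan's maximum principle, we obtain
$$(\kappa-\varepsilon)Q_I-C_\varepsilon\mu(M)\le\|SP\|_2^2\le\Sigma_\mu\Big(\frac{6Q_I}{\varepsilon\lambda}\Big).\tag{5.2}$$

Since $\Sigma_\mu(t)\le C_\mu\log(2+t)$, inequality (5.2) forces $Q_I\le C_{\mu,\varepsilon}\log(1/\lambda)$ for $\lambda\le\frac12$, uniformly in $I$. For large $t=1/\lambda$, the argument of $\Sigma_\mu$ in (5.2) is thus at most $t\log^2t$. With (5.1) this gives
$$(\kappa-\varepsilon)F_\mu(1/t)\le(1+\varepsilon)\Sigma_\mu(t\log^2t)+C_\varepsilon\mu(M).$$
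So $F_\mu(1/t)=O(\log t)$. Since $\varepsilon$ is arbitrary, the second inequality in (1.2) follows.

Because $\log(t\log^2t)\sim\log t$, (1.2) shows that $\Sigma_\mu(t)/\log t$ and $\kappa F_\mu(1/t)/\log t$ have the same upper limit and the same lower limit.

*Step 3: the total mass.* Let $\mu$ be finite. For $\mu$-a.e. $x$,
$$c(x):=\inf_{r\le1}r^{-d}\mu(B(x,r))>0.$$
Indeed, by the $5r$-covering lemma, a bounded part of $\{c=0\}$ is covered by balls with $\mu(B(x_i,r_i))<\varepsilon r_i^d$ such that the $B(x_i,r_i/5)$ are disjoint. Comparing volumes shows that its mass is $O(\varepsilon)$.

Now $f_\lambda(x)\ge d^{-1}\log(c(x)/\lambda)$. By Fatou's lemma and Step 2, if $T_\mu\in\mathcal M_{1,\infty}$ then
$$\liminf_{t\to\infty}\frac{\Sigma_\mu(t)}{\log t}\ge\frac\kappa d\,\mu(M).\tag{5.3}$$
For an arbitrary Radon measure with $T_\mu\in\mathcal M_{1,\infty}$, apply (5.3) to its restrictions to compact sets. This shows that (5.3) still holds, so $\mu$ is finite.

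The characterisation is proved. Statements (a) and (b) follow from the equality of the upper and lower limits, from (5.3), and from the criterion of [LSS]. ∎

### Proof of Corollary 5

Put $A(x)=\sup_{r\le1}r^{-\beta}\mu(B(x,r))$. It is finite $\mu$-a.e., so $D\ge\beta$ a.e. Also $D\le d$ a.e., by Step 3. The definition of $D$ gives
$$f_\lambda(x)/\log(1/\lambda)\to1/D(x)\qquad\mu\text{-a.e.}$$
Since $\mu(B(x,s))\log(e/s)\le C_\beta A(x)s^{\beta/2}$, we have $f_\lambda(x)\le\frac2\beta\log_+(C_\beta A(x)/\lambda)$. Dominated convergence and Theorem 4 prove the first statement.

For the second statement we may assume $V\ge0$, by linearity. Let $\mu=V\nu$. The Lebesgue differentiation theorem gives $D=\beta$ $\mu$-a.e.

On $\operatorname{supp}\nu$, the function $A$ is comparable to the local Hardy–Littlewood maximal function of $V$ with respect to $\nu$. The maximal inequality $\nu\{A>\xi\}\le C_\nu\,\xi^{-1}\int_{V>\xi/C_\nu}V\,d\nu$ implies $\int_{A>1}A\,d\nu<\infty$. On $\{A>1\}$ we have $V\log A\le V\log_+V+A$. Thus $\int\log_+A\,d\mu<\infty$, and the first statement applies. ∎

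## 6. Proofs of Theorems 1–3

### Proof of Theorem 1

(a) Apply Proposition 4.2 with $E=M$ and $t=t_0$. The omitted terms of $\mathcal N_\mu(\lambda)$, those with $m>\lambda/t_0$, total at most $2t_0\mu(M)/\lambda$. This proves the first inequality. The second is Proposition 3.2 with $E=M$ and $J=1$.

(b) If $T_\mu\in\mathcal L_{1,\infty}$, then (5.3) gives $\frac\kappa d\mu(M)\le\|T_\mu\|_{1,\infty}$. Both inequalities now follow from (a), because $\sum_\sigma w_1(\sigma/\lambda)\le C$.

(c) One implication is the first inequality of (a). Conversely, suppose $\mathcal N_\mu(\lambda)=O(\lambda^{-\theta})$ near 0. By Lemma 2.1, $\lambda^\theta\mathcal N_\mu(\lambda)$ is bounded on $(0,\infty)$. Apply Proposition 3.2 with $\gamma=\theta$. ∎

### Proof of Theorem 2

We use two classical facts [BS1, BS2].

- **(W1)** If $V_0\ge0$ is bounded and compactly supported, then $\lambda n_{V_0\,d\mathrm{vol}}(\lambda)\to\frac\kappa d\int V_0$. This is the Birman–Solomyak formula for the weighted pseudodifferential operator $V_0^{1/2}GV_0^{1/2}$.
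- **(W2)** For bounded $K\subset M$, the $k$-th singular value of the restriction map $H^d(M)\to L^2(K)$ is $O(1/k)$.

The bound on the lower limit follows from (W1) by monotonicity in $V$.

By Theorem 1(b), $\mu$ is finite and $\sigma\mathcal N_\mu(\sigma)$ is bounded. Write
$$\iota_E=\mathbf 1_E\iota,\qquad\Gamma(E)=\limsup_{\lambda\to0}\lambda\,n(\iota_E,\lambda),\qquad\Theta=\limsup_{\lambda\to0}\lambda\,\mathcal N_\mu(\lambda).$$
Fix $o\in M$. For $A>1$ put
$$K_A=\{x\in B(o,A):V(x)\le A,\ \ A^{-1}\le r^{-d}\mu(B(x,r))\le A\text{ for all }r\le1\}$$
and $E_A=M\setminus K_A$. By Lebesgue differentiation, $\mu(E_A)\downarrow0$ as $A\to\infty$.

*Step 1: separating the Weyl term.* We claim that
$$\Gamma(M)=\frac\kappa d\,\mu(M)+\lim_{A\to\infty}\Gamma(E_A).\tag{6.1}$$

Fix a small $\varepsilon>0$. Call an operator $X$, which may depend on $\lambda$, *negligible* if $n(X,\varepsilon^2\lambda)\le\varepsilon/\lambda$ for all small $\lambda$. Choose $A$ with $\frac\kappa d\mu(E_A)<\varepsilon^3$.

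For $R>1$, let $P_-,P_0,P_+$ be the spectral projections of $L^{d/2}$ for the intervals $[0,1/(R\lambda))$, $[1/(R\lambda),R/\lambda]$ and $(R/\lambda,\infty)$. They are orthogonal projections in $H$. Choose first $R$ large, and then any sufficiently large $A'>A$. The following four operators are then negligible.

1. $\iota_{K_A}P_+$, because its squared norm is at most $A\lambda/R$.
2. $\iota_{K_A}P_-$. The map $P_-:H\to H^d(M)$ has norm at most $(R\lambda)^{-1/2}$. So (W2) gives $n(\iota_{K_A}P_-,\varepsilon^2\lambda)\le C_A/(\varepsilon\sqrt R\,\lambda)$.
3. $\iota_{E_{A'}}P_0$. Inequality (2.4) with $s^d=\lambda/R$ gives $|P_0u(x)|\le CR\|u\|_H$. So $\|\iota_{E_{A'}}P_0\|_2^2\le CR^2\mu(E_{A'})$.
4. $\iota_{K_{A'}\setminus K_A}$, by (W1) and the choice of $A$.

Subtracting these four operators from $\iota$ leaves
$$\iota_{K_A}P_0+\iota_{E_{A'}}(1-P_0).$$
The two summands have orthogonal initial spaces and orthogonal ranges, so their counting functions add. They differ from $\iota_{K_A}$ and $\iota_{E_{A'}}$ by two and by one negligible operator, respectively. Put $\tilde n(\lambda)=n(\iota_{K_A},\lambda)+n(\iota_{E_{A'}},\lambda)$. By (2.1), for small $\lambda$,
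$$\tilde n\big((1+6\varepsilon)^2\lambda\big)-\frac{7\varepsilon}\lambda\le n_\mu(\lambda)\le\tilde n\big((1-4\varepsilon)^2\lambda\big)+\frac{4\varepsilon}\lambda.$$
By (W1), $\limsup\lambda\tilde n(\lambda)=\frac\kappa d\mu(K_A)+\Gamma(E_{A'})$. Letting $A'\to\infty$ and then $\varepsilon\to0$ proves (6.1).

*Step 2: the upper estimate.* Proposition 3.2 with $\gamma=1$ gives
$$\Gamma(E_A)\le C\big(J\mu(E_A)+2^{-\eta J}\mu(M)+\Theta\big).$$
Letting $A\to\infty$ and then $J\to\infty$, we get $\lim_A\Gamma(E_A)\le C\Theta$.

*Step 3: the lower estimate.* On $K_A$ we have $\ell_m\le d^{-1}\log(2A^2)$ for all $m$. Put $t=\max(t_0,2d^{-1}\log(2A^2))$. By (2.3), every core $C_m(x)$ with $\ell_m(x)>t$ lies in $E_A$. Proposition 4.2 therefore gives
$$\lambda\,\mathcal N_\mu(\lambda)\le24\,\lambda\,n(\iota_{E_A},c\lambda)+\sum_{\lambda/t<m\le\lambda}\frac\lambda m\,\mu\{\ell_m>1\}.$$
At $\mu$-a.e. $x$, the ratio $r^{-d}\mu(B(x,r))$ has a finite positive limit as $r\to0$. Hence $\ell_m(x)\to d^{-1}\log2<1$ as $m\to0$. The last sum thus tends to zero with $\lambda$, and $\Theta\le C\,\Gamma(E_A)$ with $C$ independent of $A$.

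Steps 2 and 3, together with (6.1), prove the theorem. ∎

### Proof of Theorem 3

By [GNY], $N_-(V)\ge c\int_{\mathbb R^2}V$ with an absolute constant $c>0$. So we may assume $V\in L^1$. Then $\mu$ is a finite absolutely continuous measure on $S^2$.

The Dirichlet integral is conformally invariant. Moreover, logarithmic cutoffs approximate any $u\in C^\infty(S^2)$, both in $H^1(S^2)$ and in $L^2(\mu)$, by smooth functions vanishing near the pole. Hence $N_-(\alpha V)$ is the Morse index of
$$\int_{S^2}|\nabla u|^2-\alpha\int|u|^2d\mu\qquad\text{on }C^\infty(S^2).$$

We always have $\int|\nabla u|^2\le\|u\|_H^2$. The spherical harmonics of degree less than $k$ span a space of dimension $k^2$. On its orthogonal complement, $\int|\nabla u|^2\ge(1-\varepsilon_k)\|u\|_H^2$, where $\varepsilon_k=(k^2+k+1)^{-1}$. Therefore, for all $k\ge1$,
$$n_\mu(1/\alpha)\le N_-(\alpha V)\le k^2+n_\mu\big((1-\varepsilon_k)/\alpha\big).\tag{6.2}$$

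Part (a) follows from (6.2) and Theorem 1(c).

For (b), either condition implies $T_\mu\in\mathcal L_{1,\infty}$, by (6.2) and Theorem 1(c). Letting $k\to\infty$ in (6.2) shows that $\alpha^{-1}N_-(\alpha V)$ and $\alpha^{-1}n_\mu(1/\alpha)$ have the same upper and lower limits. Since $\kappa/d=1/(4\pi)$ for $d=2$, Theorem 2 completes the proof. ∎
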